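\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,textwidth=15.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mF}{\mathcal F}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\CH}{\mathrm{CH}}
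\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\equi}{\mathrm{equi}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Singular homology of varieties at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero the Suslin homology of a variety is the homotopy of its
symmetric powers, has long exact sequences for abstract blow-ups, and agrees for
projective varieties with Bloch's higher Chow groups of zero-cycles. In
characteristic $p$ these statements have required inverting $p$ or, for the last
two, assuming resolution of singularities. We prove all three with integral
coefficients over every perfect field. More generally, we show that
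equidimensional cycles compute the higher Chow groups of every separated scheme
of finite type over a perfect field.

The comparison with symmetric powers is an equivalence of monoids of effective
cycles, and it is valid over a field $K$ exactly when $[K:K^p]\le p$. Its
sheaf-theoretic version fails: in weights at least two, symmetric powers compute
motivic cohomology with $p$ inverted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection*{Motivation}

The singular homology of a space can be computed from chains or, by the theorem
of Dold and Thom \cite{DT}, from symmetric powers, and it satisfies excision.
Suslin and Voevodsky \cite{SV1} defined a singular homology of varieties, whose
$n$-chains are the cycles on $\Delta^n\times X$ that are finite and surjective
over the algebraic simplex $\Delta^n$. In characteristic zero it has the same two
properties, and excision identifies it with a higher Chow group when $X$ is
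projective.

In characteristic $p$ there are two obstacles. A point of a symmetric power over
an imperfect field need not come from a cycle, and the proof of excision uses
resolution of singularities. Both obstacles disappear after inverting $p$
\cite{SV1,Ke}. What is left is the following problem:
\begin{center}
\emph{Do the Dold--Thom theorem and excision hold at the characteristic?}
\end{center}
We show that both hold over every perfect field, and we determine the fields over
which the first one holds.

\subsubsection*{Effective chains}

Effective chains have a parallel in Heine's work on the homology of higher
categories \cite{He}. There, chains have coefficients in $\bN$ instead of $\bZ$.
Homology is presented by a free commutative monoid and is identified with the
strict symmetric powers, without any group completion.

We likewise state our comparison for monoids. Over a smooth base, the effective finite
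cycles on $X$ and the maps to the symmetric powers of $X$ form free commutative
monoids on one and the same set. The comparison map multiplies each generator by
a power of $p$, which measures how far a field extension is from being simple.
These powers become trivial after extracting $p$-power roots of the coordinates
of the simplices. That operation does not change the homotopy type, since
Frobenius on $\Delta^\bullet$ is homotopic to the identity.

\subsubsection*{Excision}

Symmetric powers are schemes, so they can be evaluated on valuation rings. Over a
perfect valuation ring they form the free commutative monoid on a set of points,
and excision for this set is the valuative criterion of properness.

To get from valuation rings back to simplices we prove an acyclicity theorem: a
presheaf with transfers that vanishes on perfect valuation rings has an acyclic
Suslin complex over the ground field. Here Temkin's inseparable local
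uniformization \cite{Te} replaces resolution of singularities. No coefficient is
inverted, because Frobenius is invertible on the ground field. The same theorem
applies to cycles of any dimension.

\section{Main results}

Throughout, $K$ is a field of characteristic $p>0$ and $k$ is a perfect field of
characteristic $p$. We write $H^S_*(X)$ for Suslin homology with integral
coefficients, and $\Sym(X)=\coprod_{d\ge0}\Sym^d(X)$.

\subsubsection*{The Dold--Thom theorem}

\begin{maintheorem}[Theorem \ref{doldthom}, Corollary \ref{sharp}]\label{A}
The following conditions on $K$ are equivalent:
\begin{enumerate}
\item $[K:K^p]\le p$.
\item For every quasi-projective $K$-scheme $X$ and every $n\ge 0$ the canonical
map
\[ H^S_n(X)\to \pi_n\big(\Hom(\Delta^\bullet,\Sym(X))^+\big) \]
is an isomorphism.
\end{enumerate}
If they hold, the map from the simplicial monoid of effective finite cycles to
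$\Hom(\Delta^\bullet,\Sym(X))$ is a weak equivalence before group completion.
\end{maintheorem}

Condition (1) covers perfect fields, global fields and local fields.

\subsubsection*{Symmetric powers in higher weights}

The motivic complex $\bZ(n)$ is built from finite cycles on $\Gm^{\wedge n}$.
Let $\bZ^{\sym}(n)$ be the complex built in the same way from symmetric powers.

\begin{maintheorem}[Corollary \ref{weights}]\label{B}
Over every field of characteristic $p$ there are quasi-isomorphisms
\[ \bZ^{\sym}(n)\simeq\bZ(n)\quad (n\le1),\qquad
   \bZ^{\sym}(n)\simeq\bZ(n)[1/p]\quad (n\ge2). \]
\end{maintheorem}

So the inversion of $p$ in Voevodsky's motivic Dold--Thom theorem \cite{V4}
cannot be avoided. From weight two on, the symmetric powers carry it out
themselves.

\subsubsection*{Excision for singular homology}

\begin{maintheorem}[Theorem \ref{blowup}]\label{C}
Let $\pi:X'\to X$ be a proper map of quasi-projective $k$-schemes that is an
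isomorphism over the complement of a closed subscheme $Z$, and let
$Z'=\pi^{-1}(Z)$. There is a long exact sequence
\[ \dots\to H^S_n(Z')\to H^S_n(Z)\oplus H^S_n(X')\to H^S_n(X)
   \to H^S_{n-1}(Z')\to\dots \]
\end{maintheorem}

\subsubsection*{Comparison with higher Chow groups}

\begin{maintheorem}[Theorem \ref{localization}, Theorem \ref{chow}]\label{D}
Let $r\ge0$. On separated $k$-schemes of finite type the complexes
$z_{\equi}(X,r)(\Delta^\bullet)$ of equidimensional cycles satisfy localization,
and
\[ H_n\big(z_{\equi}(X,r)(\Delta^\bullet)\big)\cong \CH_r(X,n). \]
In particular, $H^S_n(X)\cong\CH_0(X,n)$ for every proper $k$-scheme $X$.
\end{maintheorem}

\subsubsection*{Relation to other work}

Suslin and Voevodsky \cite[Theorem 6.8]{SV1} compare finite cycles with symmetric
powers after inverting $p$. The motivic form of this comparison \cite{V4} is the
geometric input to the suspension theorem of Asok, Bachmann and Hopkins
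\cite{ABH}, who accordingly invert $p$ in positive characteristic. The
discrepancy between cycles and points of Chow schemes over imperfect fields is
classical \cite[I.4]{Ko}, and we claim no novelty for Lemma \ref{fields}. The
interplay of Frobenius, weights and $p$-divisibility is familiar from
\cite{GeL,EK}. For recent work on Frobenius in framed motives and on
Eilenberg--MacLane spaces at the characteristic, see \cite{Ga,BH}; we do not use
it.

Under resolution of singularities, Theorems \ref{C} and \ref{D} are due to
Friedlander, Suslin and Voevodsky \cite{FV,Su,V1}. Kelly \cite{Ke} proved them
without that hypothesis after inverting $p$. Geisser \cite{Ge} studied the
$p$-part of Suslin homology assuming resolution. For affine schemes the
comparison in Theorem \ref{D} is Suslin's moving lemma, which we use. To our
knowledge the integral statements were open in general.

Theorem \ref{acyclic} is modelled on Voevodsky's acyclicity theorem
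\cite[Theorem 4.1.2]{V1}. The idea of using Cisinski's descent theorem \cite{Ci}
to avoid resolution appears in \cite{Ke}. The use of Temkin's theorem to treat
perfect valuation rings as smooth appears in \cite{AD,KM}. From \cite{He} we take
the idea of stating Theorem \ref{A} before group completion, but none of its theorems.

Theorems \ref{C} and \ref{D} concern homology over a perfect ground field. We do
not prove the corresponding statements for complexes of sheaves, which would also
cover imperfect fields.

\subsubsection*{Notation and terminology}

We write
\begin{itemize}
\item $\Sch_K$ for the category of separated $K$-schemes of finite type, and
$\Sm_K$ for its full subcategory of smooth schemes.
\item $\Delta^n=\Spec K[t_0,\dots,t_n]/(\sum t_i-1)$.
\item $\bN[T]$ for the free commutative monoid on a set $T$, and $M^+$ for the
group completion of a commutative monoid $M$, formed degreewise if $M$ is
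simplicial.
\item $C_*\mF(S)=\mF(S\times\Delta^\bullet)$ for a presheaf of abelian groups
$\mF$ on $\Sm_K$.
\item $\map$ for mapping spectra.
\item $\bar L$ for an algebraic closure of a field $L$, and $L^s\subset\bar L$
for the separable closure.
\end{itemize}
If $\mF$ is a presheaf on $\Sm_K$ and $R=\colim A_i$ is a filtered colimit of
smooth algebras, we put $\mF(R)=\colim\mF(\Spec A_i)$. This does not depend on
the presentation of $R$. We evaluate presheaves on $\Sch_K$ on arbitrary
$K$-algebras in the same way, using finitely generated algebras $A_i$.

\section{Recollection on algebraic cycles}

We collect the results from the literature on which the proofs depend.

\subsection{Finite and equidimensional cycles}

Our references are \cite{SV2}, \cite{FV} and \cite[Lectures 1, 2, 16--18]{MVW}.

\begin{definition}
Let $X\in\Sch_K$, let $S\in\Sm_K$ be connected, and let $r\ge 0$.
\begin{enumerate}
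\item $\bN_{\tr}(X)(S)$ is the free commutative monoid on the integral closed
subschemes of $S\times X$ that are finite and surjective over $S$. We put
$\bZ_{\tr}(X)=\bN_{\tr}(X)^+$.
\item $z_{\equi}(X,r)(S)$ is the free abelian group on the integral closed
subschemes of $S\times X$ that dominate $S$ and whose non-empty fibers over $S$
have dimension $r$.
\item The Suslin homology of $X$ is
$H^S_n(X)=H_n(\bZ_{\tr}(X)(\Delta^\bullet))$.
\end{enumerate}
\end{definition}

\begin{remark}\label{generic}
Pullback of relative cycles makes these into presheaves on $\Sm_K$, and
$\bZ_{\tr}(X)$ and $z_{\equi}(X,r)$ are presheaves with transfers. The first is
covariant in $X$. The second is covariant for closed immersions and contravariant
for open immersions. If $X$ is proper, then $\bZ_{\tr}(X)=z_{\equi}(X,0)$.

A cycle is determined by its generic fiber. On generic fibers, pullback along a
dominant map of connected smooth schemes is flat pullback along the extension of
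function fields.
\end{remark}

\begin{notation}
Let $z_r(X,\bullet)$ be Bloch's cycle complex. In degree $n$ it is generated by
the integral closed subschemes of $\Delta^n\times X$ of dimension $r+n$ that meet
all faces properly. Its homology groups are $\CH_r(X,n)$. It contains
$z_{\equi}(X,r)(\Delta^\bullet)$ as a subcomplex, compatibly with closed and open
immersions.
\end{notation}

Suslin's moving lemma \cite[Theorem 2.1]{Su}, \cite[Theorem 18.3]{MVW} reads:

\begin{theorem}\label{moving}
If $X\in\Sch_K$ is affine and integral and $r\ge0$, the inclusion
$z_{\equi}(X,r)(\Delta^\bullet)\subset z_r(X,\bullet)$ is a quasi-isomorphism.
\end{theorem}

The localization theorem is due to Bloch \cite{Bl} for quasi-projective schemes
and to Levine \cite{Le} in general:

\begin{theorem}\label{bloch}
If $Z$ is a closed subscheme of $X\in\Sch_K$, restriction is a quasi-isomorphism
\[ z_r(X,\bullet)/z_r(Z,\bullet)\to z_r(X\setminus Z,\bullet). \]
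\end{theorem}

\subsection{Symmetric powers}

\begin{notation}
Let $X$ be quasi-projective over $K$. The quotient $\Sym^d(X)=X^d/\Sigma_d$ is
quasi-projective, and $X^d\to\Sym^d(X)$ is finite and surjective. The scheme
$\Sym(X)$ is a commutative monoid. We put
\[ \bN_{\sym}(X)(S)=\Hom_K(S,\Sym(X)),\qquad \bZ_{\sym}(X)=\bN_{\sym}(X)^+. \]
For every field $L\supset K$ we have
$\Sym(X)(L)\subset\Sym(X)(\bar L)=\bN[X(\bar L)]$.
\end{notation}

\begin{notation}
Let $x$ be a closed point of $X_L$, and let $L(x)_s$ be the separable closure of
$L$ in the residue field $L(x)$. We define
\begin{itemize}
\item $e(x)$ by $p^{e(x)}=[L(x):L(x)_s]$,
\item $f(x)$ as the least $f$ such that $L(x)^{p^f}\subset L(x)_s$,
\item $o(x)\in\bN[X(\bar L)]$ as the sum of the geometric points over $x$.
\end{itemize}
Thus $f(x)\le e(x)$. Flat pullback embeds the effective zero-cycles of $X_L$ in
$\bN[X(\bar L)]$, sending $x$ to $p^{e(x)}o(x)$.
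\end{notation}

We take the comparison map from \cite[\S 6]{SV1}; see also \cite[\S 3.1]{V4}.

\begin{theorem}\label{gamma}
There is a map $\gamma:\bN_{\tr}(X)\to\bN_{\sym}(X)$ of presheaves of monoids on
$\Sm_K$, natural in $X$, which at the generic point of a connected smooth scheme
is the embedding $x\mapsto p^{e(x)}o(x)$.
\end{theorem}

\subsection{Descent and valuation rings}

\begin{definition}
A presheaf of spectra on $\Sch_k$ is \emph{excisive} if it sends the empty scheme
to zero, and sends Nisnevich squares and abstract blow-up squares to cartesian
squares.
\end{definition}

\begin{theorem}\label{extension}
Let $\mF$ be a presheaf with transfers on $\Sm_k$ and
$M=R\Gamma_{\mathrm{Nis}}(-,C_*\mF)$. Then $M$ is $\bA^1$-invariant, and it is
the restriction of an excisive presheaf of spectra on $\Sch_k$.
\end{theorem}

\begin{proof}
The invariance is Voevodsky's theorem on homotopy invariant presheaves with
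transfers \cite[\S 3]{V1}, \cite[Lectures 13, 14]{MVW}. By his cancellation
theorem \cite{V2}, the functor from effective motives to motives is fully
faithful. Forgetting transfers, we get $E\in\SH(k)$ with
$M\simeq\map(\Sigma^\infty(-)_+,E)$. The presheaf that sends $s:X\to\Spec k$ to
$\map_{\SH(X)}(\mathbf 1,s^*E)$ extends $M$, and it is excisive by
\cite[Proposition 3.7]{Ci}.
\end{proof}

Excisive presheaves are hypersheaves for the cdh topology \cite{V3}, and henselian
valuation rings give a conservative family of points for this topology
\cite{GoL,GK}. Together these facts say:

\begin{theorem}\label{points}
Let $G,P$ be presheaves of spectra on $\Sch_k$. If $P$ is excisive and
$G(V)\simeq0$ for every henselian valuation ring $V\supset k$, then
$\map(G,P)\simeq0$.
\end{theorem}

Finally we need inseparable local uniformization.

\begin{theorem}\label{temkin}
Every perfect valuation ring $V\supset k$ is the filtered union of its smooth
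$k$-subalgebras.
\end{theorem}

\begin{proof}
Let $B\subset V$ be a finitely generated subalgebra with fraction field $L_0$. By
\cite[Theorem 1.3.2]{Te} there is a finite purely inseparable extension $L_1/L_0$
such that the valuation ring of $L_1$ over $V\cap L_0$ contains a smooth
$k$-algebra that contains $B$. As $V$ is perfect, this valuation ring is a
subring of $V$.
\end{proof}

\section{The Dold--Thom theorem and excision}

We first describe the monoids $\bN_{\sym}(X)(S)$ and deduce Theorems \ref{A} and
\ref{B}. We then prove the acyclicity theorem and deduce Theorems \ref{C} and
\ref{D}.

\subsection{Symmetric powers are free commutative monoids}

In this subsection $X$ is a quasi-projective $K$-scheme.

\begin{lemma}\label{fields}
Let $L\supset K$ be a field. The submonoid $\Sym(X)(L)$ of $\bN[X(\bar L)]$ is
freely generated by the elements $p^{f(x)}o(x)$, where $x$ runs through the closed
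points of $X_L$.
\end{lemma}

\begin{proof}
Let $z=\sum m_iy_i\in\bN[X(\bar L)]$ have degree $d$. Choose an affine open
$\Spec A\subset X$ that contains the images of the $y_i$. For a finite family
$a_1,\dots,a_s$ of algebra generators of $A$ put
\[ P_z=\prod_i\Big(t-\sum_ju_ja_j(y_i)\Big)^{m_i}\in\bar L[t,u_1,\dots,u_s]. \]
The ring $(A^{\otimes d})^{\Sigma_d}$ is spanned over $K$ by orbit sums of pure
tensors of basis elements. These occur, up to sign, among the coefficients of
$(t-\sum u_ja_j)^{\otimes d}$ as the family varies. So $z$ is $L$-rational if and
only if $P_z\in L[t,u]$ for every such family.

Fix a family. Let $y$ be a geometric point over a closed point $x$, and put
$\alpha_y=\sum u_ja_j(y)$. Distinct points $y$ give distinct elements $\alpha_y$.
The conjugates of $\alpha_y$ over $L(u)$ are the $\alpha_{y'}$ with $y'$ over $x$.
The element
\[ \alpha_y^{p^g}=\sum u_j^{p^g}a_j(y)^{p^g} \]
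is separable over $L(u)$ if and only if it lies in $L^s[u]$. Since the $a_j(y)$
generate $L(x)$ over $L$, this happens exactly for $g\ge f(x)$. Hence the minimal
polynomial of $\alpha_y$ over $L(u)$ is $P_{p^{f(x)}o(x)}$.

By unique factorization in $L(u)[t]$, the polynomial $P_z$ has coefficients in $L$
if and only if $z$ is a sum of elements $p^{f(x)}o(x)$. These elements have
disjoint supports, so they generate freely.
\end{proof}

\begin{remark}\label{simple}
We have $e(x)=f(x)$ if $L(x)$ is a simple extension of $L$, for instance if
$X=\Gm$. The same holds for all $X$ if $[L:L^p]\le p$. Indeed, $L(x)_s$ then
satisfies the same inequality, and $L(x)$ is contained in
$(L(x)_s)^{1/p^{f(x)}}$, which has degree at most $p^{f(x)}$ over $L(x)_s$.
\end{remark}

\begin{proposition}\label{free}
Let $S\in\Sm_K$ be connected with function field $L$. Then $\bN_{\sym}(X)(S)$ is
freely generated by the elements $p^{f(x)}o(x)$, where $x$ runs through the closed
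points of $X_L$ whose closure in $S\times X$ is finite over $S$.
\end{proposition}

\begin{proof}
Restriction embeds $\bN_{\sym}(X)(S)$ in $\Sym(X)(L)$. Let $S\to\Sym^d(X)$ be a
map with $d\geq 1$. The scheme $S\times_{\Sym^d(X)}X^d$ is finite over $S$. Its
image in $S\times X$ under the first projection $X^d\to X$ is therefore closed and
finite over $S$. This image contains every point $x$ in the support of the generic
value of the map.

Conversely, suppose that the closure $W$ of $x$ is finite over $S$. Let $S'$ be
the normalization of $S$ in a finite normal extension of $L$ that contains $L(x)$.
Every geometric point over $x$ extends to a map $S'\to W$. So $p^{f(x)}o(x)$
extends to a map $S'\to\Sym^d(X)$, where $d$ is its degree. The image of $S'$ in
$S\times\Sym^d(X)$ is finite over $S$, and it is birational to $S$ by Lemma
\ref{fields}. Since $S$ is normal, this image is the graph of a morphism.
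\end{proof}

\begin{corollary}\label{diagonal}
The monoids $\bN_{\tr}(X)(S)$ and $\bN_{\sym}(X)(S)$ are free on the same set, and
$\gamma$ multiplies the generator indexed by $x$ by $p^{e(x)-f(x)}$. In
particular, $\gamma$ is injective and induces an isomorphism
$\bZ_{\tr}(X)[1/p]\cong\bZ_{\sym}(X)[1/p]$.
\end{corollary}

\begin{corollary}\label{limit}
Let $R=\colim A_i$ be a filtered colimit of smooth $K$-domains along injective
maps. Suppose that the fraction field $L$ of $R$ satisfies $[L:L^p]\le p$. Then
\[ \gamma:\bN_{\tr}(X)(R)\to\bN_{\sym}(X)(R) \]
is bijective.
\end{corollary}

\begin{proof}
The map is injective by Corollary \ref{diagonal}. Let
$z\in\bN_{\sym}(X)(A_i)$. By Lemma \ref{fields} and Remark \ref{simple}, the image
of $z$ in $\Sym(X)(L)$ is an effective zero-cycle on $X_L$. This cycle is the flat
pullback of an effective zero-cycle $z'$ over the fraction field of some $A_j$
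with $j\ge i$.

The cycle $z'$ and the generic value of $z|_{A_j}$ agree in $\bN[X(\bar L)]$. By
Proposition \ref{free}, the points of $z'$ have finite closures over $\Spec A_j$.
So $z'$ defines an element of $\bN_{\tr}(X)(A_j)$, and $\gamma$ sends it to
$z|_{A_j}$.
\end{proof}

\subsection{The Dold--Thom theorem for effective cycles}

We apply Corollary \ref{limit} to simplices whose coordinates have all $p$-power
roots.

\begin{notation}
Let $\varphi:\Delta^n\to\Delta^n$ be the $K$-morphism $(t_i)\mapsto(t_i^p)$. The
cosimplicial structure maps are given by sums of coordinates, so $\varphi$ is an
endomorphism of the cosimplicial scheme $\Delta^\bullet$. Let
\[ R_n=K[t_1^{1/p^\infty},\dots,t_n^{1/p^\infty}] \]
be the colimit of the ring of functions on $\Delta^n$ along $\varphi^*$.
\end{notation}

\begin{lemma}\label{frobenius}
For every presheaf of sets $\mF$ on $\Sm_K$ the map
$\mF(\Delta^\bullet)\to\mF(R_\bullet)$ is a weak equivalence of simplicial sets.
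\end{lemma}

\begin{proof}
The target is the sequential colimit of $\mF(\Delta^\bullet)$ along $\varphi^*$.
So it suffices to show that $\varphi^*$ is simplicially homotopic to the identity.
For an order preserving map $\alpha:[n]\to[1]$ put
$s_\alpha=\sum_{\alpha(i)=1}t_i$, and define
\[ h_\alpha:\Delta^n\to\Delta^n,\qquad
   h_\alpha(t)=(1-s_\alpha)\,t+s_\alpha\,\varphi(t). \]
For $\theta:[m]\to[n]$ the map $\theta_*:\Delta^m\to\Delta^n$ is linear, commutes
with $\varphi$ and satisfies $s_\alpha\theta_*=s_{\alpha\theta}$. Hence
$h_\alpha\theta_*=\theta_*h_{\alpha\theta}$. So $(a,\alpha)\mapsto h_\alpha^*a$ is
a simplicial homotopy. At the two constant maps $\alpha$ it is the identity and
$\varphi^*$.
\end{proof}

\begin{theorem}\label{doldthom}
Suppose that $[K:K^p]\le p$, and let $X$ be quasi-projective over $K$. The maps
\[ \bN_{\tr}(X)(\Delta^\bullet)\to\bN_{\sym}(X)(\Delta^\bullet),\qquad
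   \bZ_{\tr}(X)(\Delta^\bullet)\to\bZ_{\sym}(X)(\Delta^\bullet) \]
are weak equivalences.
\end{theorem}

\begin{proof}
Let $L_n$ be the fraction field of $R_n$. The differentials of the coordinates
vanish in the colimit, so
$\Omega^1_{L_n/\mathbb F_p}\cong\Omega^1_{K/\mathbb F_p}\otimes_KL_n$. Hence
$[L_n:L_n^p]=[K:K^p]\le p$. By Corollary \ref{limit}, the map
$\bN_{\tr}(X)(R_\bullet)\to\bN_{\sym}(X)(R_\bullet)$ is an isomorphism. The same
then holds for the group completions. Now apply Lemma \ref{frobenius} to all four
presheaves.
\end{proof}

\subsection{A Verschiebung on symmetric powers}

Next we show that symmetric powers invert $p$ in weights at least two. The reason
is that the transpose of the Frobenius of $\Gm^2$ is divisible by $p$ as a map to
the symmetric powers.

\begin{notation}
Let $Y$ be quasi-projective over $K$, and let $\epsilon_i$ be the endomorphism of
$Y\times\Gm^n$ that replaces the $i$-th coordinate of $\Gm^n$ by $1$. We write
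$\bZ_{\tr}(Y_+\wedge\Gm^{\wedge n})$ and $\bZ_{\sym}(Y_+\wedge\Gm^{\wedge n})$ for
the images of the idempotent $\prod_i(1-\epsilon_i)$ on
$\bZ_{\tr}(Y\times\Gm^n)$ and $\bZ_{\sym}(Y\times\Gm^n)$. For $Y=\Spec K$ we put
\[ \bZ(n)=C_*\bZ_{\tr}(\Gm^{\wedge n})[-n],\qquad
   \bZ^{\sym}(n)=C_*\bZ_{\sym}(\Gm^{\wedge n})[-n]. \]
\end{notation}

\begin{construction}\label{kleisli}
Let $Y,Z$ be quasi-projective, let $T$ be $\Spec K$ or $\bA^1$, and let
$g:Z\times T\to\Sym^q(Z)$ be a morphism. Over a field, quotients by finite groups
commute with products. So there is a map $Y\times\Sym^q(Z)\to\Sym^q(Y\times Z)$,
and the $\Sigma_d$-invariant composite
\[ (Y\times Z)^d\times T\to(Y\times\Sym^q(Z))^d\to\Sym^q(Y\times Z)^d
   \to\Sym^{dq}(Y\times Z) \]
descends to $\Sym^d(Y\times Z)\times T$. We obtain additive maps
\[ g_\sharp:\bZ_{\sym}(Y\times Z)(S)\to\bZ_{\sym}(Y\times Z)(S\times T), \]
natural in $S\in\Sm_K$. On geometric points $g_\sharp$ is the linear extension of
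$(y,z)\mapsto y\times g(z,s)$, where $s$ is the point of $T$. Since smooth schemes
are reduced, identities between such maps can be checked on geometric points.

For $T=\bA^1$, the two endomorphisms obtained at $s=0$ and $s=1$ are chain
homotopic on $C_*\bZ_{\sym}(Y\times Z)(S)$, by \cite[Lemma 2.18]{MVW}.
\end{construction}

\begin{theorem}\label{invert}
Let $Y$ be quasi-projective over $K$, let $S\in\Sm_K$ and let $n\ge2$.
Multiplication by $p$ is invertible on the homology of
$C_*\bZ_{\sym}(Y_+\wedge\Gm^{\wedge n})(S)$.
\end{theorem}

\begin{proof}
Replacing $Y$ by $Y\times\Gm^{n-2}$ and passing to a summand, we may assume that
$n=2$.

Let $L=K(x_1,x_2)$ be the function field of $\Gm^2$. The closed point
$x=(x_1^{1/p},x_2^{1/p})$ of $(\Gm^2)_L$ has $e(x)=2$ and $f(x)=1$. Its closure is
finite over $\Gm^2$. By Proposition \ref{free} it defines a morphism
\[ v:\Gm^2\to\Sym^p(\Gm^2). \]
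The composite of $v$ with $(a_1,a_2)\mapsto(a_1^p,a_2^p)$ is the diagonal, since
this holds generically. So on geometric points
$v(a_1,a_2)=p\,[(a_1^{1/p},a_2^{1/p})]$.

The scheme $\Sym^p(\Gm)$ classifies monic polynomials of degree $p$ with
invertible constant term. The polynomial
\[ (1-s)(w^p-a)+s\,(w-a)(w-1)^{p-1} \]
in the variable $w$ is monic with constant term $-a$. It therefore defines a map
$h:\Gm\times\bA^1\to\Sym^p(\Gm)$ with
\[ h(a,0)=p\,[a^{1/p}],\qquad h(a,1)=[a]+(p-1)[1]. \]
Let $T_i$ be the endomorphism of $\bZ_{\sym}(Y\times\Gm^2)$ induced by $h(-,0)$ in
the $i$-th coordinate. By Construction \ref{kleisli}, $T_i$ is chain homotopic to
$1+(p-1)\epsilon_i$. On geometric points we find
\[ T_1T_2=p\,v_\sharp. \]
Put $\rho=(1-\epsilon_1)(1-\epsilon_2)$. Since $\epsilon_i\rho=0$, we get
\[ p\cdot\rho\,v_\sharp\,\rho=\rho\,T_1T_2\,\rho\simeq
   \rho\,(1+(p-1)\epsilon_1)(1+(p-1)\epsilon_2)\,\rho=\rho. \]
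So $\rho v_\sharp\rho$ is inverse to $p$ on the homology of the image of $\rho$.
\end{proof}

\begin{corollary}\label{weights}
For $n\le1$ the map $\gamma:\bZ(n)\to\bZ^{\sym}(n)$ is an isomorphism. For $n\ge2$
it is identified, up to sectionwise quasi-isomorphism, with
$\bZ(n)\to\bZ(n)[1/p]$.
\end{corollary}

\begin{proof}
The first claim follows from Remark \ref{simple} and Corollary \ref{diagonal}. For
$n\ge2$ the map $\bZ^{\sym}(n)\to\bZ^{\sym}(n)[1/p]$ is a sectionwise
quasi-isomorphism by Theorem \ref{invert}. Its target is $\bZ(n)[1/p]$ by
Corollary \ref{diagonal}.
\end{proof}

\begin{corollary}\label{sharp}
If $[K:K^p]\ge p^2$, the map
$H^S_0(\Gm^2)\to\pi_0(\bZ_{\sym}(\Gm^2)(\Delta^\bullet))$ is not an isomorphism.
\end{corollary}

\begin{proof}
On the summand of $\Gm^{\wedge2}$ the source is the Milnor $K$-group $K_2^M(K)$,
by \cite[Theorem 5.1]{MVW}. The target is $p$-divisible by Theorem \ref{invert}.
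Choose $p$-independent elements $a,b\in K$. The homomorphism
$\mathrm{dlog}:K_2^M(K)\to\Omega^2_{K/\mathbb F_p}$ sends $\{a,b\}$ to
$da/a\wedge db/b\ne0$, and its target is killed by $p$. So $K_2^M(K)$ is not
$p$-divisible.
\end{proof}

\begin{remark}
Theorems \ref{doldthom} and \ref{invert} together imply that the motivic
cohomology of a field with $[K:K^p]\le p$ is uniquely $p$-divisible in weights at
least two. This agrees with the computation of Geisser and Levine \cite{GeL}.
\end{remark}

\subsection{An acyclicity theorem}

From now on we work over the perfect field $k$. By Theorem \ref{temkin}, a
presheaf on $\Sm_k$ can be evaluated on perfect valuation rings.

\begin{construction}
Let $F_k$ be the absolute Frobenius of $\Spec k$. For an object $s:X\to\Spec k$ of
$\Sch_k$, let $\tau X$ be the scheme $X$ with structure map $F_k\circ s$. Since
$F_k$ is invertible, $\tau$ is an automorphism of the category $\Sch_k$. It does
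not change underlying schemes or morphisms, and it preserves $\Sm_k$. Absolute
Frobenius is a natural $k$-morphism $F_X:\tau X\to X$, and
$\tau(F_X)=F_{\tau X}$.

For a presheaf of spectra $G$ on $\Sch_k$ we put
\[ G^{\perf}=\colim(G\to G\tau\to G\tau^2\to\dots), \]
where the maps are induced by Frobenius. For a $k$-algebra $R$ with perfection
$R_{\perf}$ we have $G^{\perf}(R)\simeq G(R_{\perf})$.
\end{construction}

\begin{lemma}\label{perfection}
Let $G,E$ be presheaves of spectra on $\Sch_k$.
\begin{enumerate}
\item The map $\map(G^{\perf},E^{\perf})\to\map(G,E^{\perf})$ is an equivalence.
\item If $E$ is excisive, or $\bA^1$-invariant on $\Sm_k$, then so is $E^{\perf}$.
\item The map $E(k)\to E^{\perf}(k)$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Put $P=E^{\perf}$. Since $\tau(F_X)=F_{\tau X}$, the map $P\to P\tau$ induces
the shift isomorphism on homotopy groups. So it is an equivalence. For any
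presheaf $H$, naturality of Frobenius shows that the composite
\[ \map(H,P)\xrightarrow{\ \tau\ }\map(H\tau,P\tau)\to\map(H,P\tau) \]
is composition with $P\to P\tau$, and hence an equivalence. Its first map is an
equivalence because $\tau$ is an automorphism. So the second map is one too, and
therefore $\map(H\tau,P)\to\map(H,P)$ is an equivalence. Apply this to
$H=G\tau^m$ and pass to the limit over $m$.

(2): The functor $\tau$ preserves Nisnevich squares, abstract blow-up squares and
the projections $S\times\bA^1\to S$. Filtered colimits of spectra preserve
cartesian squares and equivalences.

(3): The Frobenius of $\Spec k$ is an isomorphism.
\end{proof}

\begin{theorem}\label{acyclic}
Let $\mF$ be a presheaf with transfers on $\Sm_k$ such that $\mF(V)=0$ for every
perfect valuation ring $V\supset k$. Then the complex $\mF(\Delta^\bullet)$ is
acyclic.
\end{theorem}

\begin{proof}
Let $M=R\Gamma_{\mathrm{Nis}}(-,C_*\mF)$, so that
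$M(k)\simeq\mF(\Delta^\bullet)$. Let $E$ be an excisive extension of $M$ to
$\Sch_k$, as in Theorem \ref{extension}, and put $P=E^{\perf}$. By Lemma
\ref{perfection} (2), $P$ is excisive, and its restriction $P|_{\Sm_k}$ is an
$\bA^1$-invariant Nisnevich sheaf.

We regard $\mF$ as a presheaf of Eilenberg--MacLane spectra. Let $G$ be its left
Kan extension to a presheaf of spectra on $\Sch_k$. Since $\Sm_k$ is a full
subcategory, $G$ restricts to $\mF$. The map $\mF\to C_*\mF$ is an
$\bA^1$-equivalence, and $C_*\mF\to M$ is a Nisnevich local equivalence. Using
adjunction and Lemma \ref{perfection} (1), we obtain
\[ \map(M,P|_{\Sm_k})\simeq\map(\mF,P|_{\Sm_k})\simeq\map(G,P)
   \simeq\map(G^{\perf},P). \]

Let $V\supset k$ be a henselian valuation ring. Then $V_{\perf}$ is a perfect
valuation ring, and so a filtered colimit of smooth algebras by Theorem
\ref{temkin}. Hence
\[ G^{\perf}(V)\simeq G(V_{\perf})\simeq\mF(V_{\perf})=0. \]
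By Theorem \ref{points} we have $\map(G^{\perf},P)\simeq0$. So the canonical map
$M\to P|_{\Sm_k}$ is null. On $\Spec k$ this map is an equivalence, by Lemma
\ref{perfection} (3). Therefore $M(k)\simeq0$.
\end{proof}

\begin{corollary}\label{criterion}
Let $\mF\to\mF'$ be a map of presheaves with transfers on $\Sm_k$ that is
bijective on every perfect valuation ring $V\supset k$. Then
$\mF(\Delta^\bullet)\to\mF'(\Delta^\bullet)$ is a quasi-isomorphism.
\end{corollary}

\begin{proof}
Filtered colimits are exact, so Theorem \ref{acyclic} applies to the kernel and to
the cokernel.
\end{proof}

\subsection{Excision for singular homology}

We now use symmetric powers to compute finite cycles over perfect valuation rings.

\begin{notation}
Let $V\supset k$ be a perfect valuation ring with fraction field $L$. Fix a
valuation ring $\bar V$ of $\bar L$ with $\bar V\cap L=V$. For a quasi-projective
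$k$-scheme $X$, let $X\langle V\rangle$ be the set of closed points $x$ of $X_L$
such that every geometric point $\Spec\bar L\to X$ over $x$ extends to
$\Spec\bar V$.
\end{notation}

\begin{proposition}\label{valuative}
As submonoids of the effective zero-cycles on $X_L$ we have
\[ \bN_{\tr}(X)(V)=\bN_{\sym}(X)(V)=\bN[X\langle V\rangle]. \]
\end{proposition}

\begin{proof}
The first equality follows from Theorem \ref{temkin} and Corollary \ref{limit}.
The schemes $\Sym^d(X)$ are separated and of finite type. So $\bN_{\sym}(X)(V)$ is
the set of $L$-points of $\Sym(X)$ that extend to $\Spec V$. Since $L$ is perfect,
Lemma \ref{fields} identifies the $L$-points with the effective zero-cycles on
$X_L$.

Let $z=y_1+\dots+y_d$ be an $L$-point, with $y_i\in X(\bar L)$. Suppose that $z$
extends to $V$. Since $X^d\to\Sym^d(X)$ is finite, the valuative criterion shows
that $(y_1,\dots,y_d)$ extends to $\bar V$.

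Conversely, suppose that all $y_i$ extend to $\bar V$. The resulting map
$\Spec\bar V\to\Sym^d(X)$ factors through an affine open $\Spec B$. The image of
$B$ lies in $\bar V\cap L=V$, so $z$ extends to $V$.
\end{proof}

\begin{theorem}\label{blowup}
Let $\pi:X'\to X$ be a proper map of quasi-projective $k$-schemes that is an
isomorphism over the complement of a closed subscheme $Z$, and let
$Z'=\pi^{-1}(Z)$. The map
\[ \bZ_{\tr}(X')/\bZ_{\tr}(Z')\to\bZ_{\tr}(X)/\bZ_{\tr}(Z) \]
of quotient presheaves induces a quasi-isomorphism on $\Delta^\bullet$.
\end{theorem}

\begin{proof}
Let $V\supset k$ be a perfect valuation ring. A map $\Spec\bar V\to X$ whose
generic point lies in $Z$ factors through $Z$. So by Proposition \ref{valuative}
the value of the target at $V$ is the free abelian group on
$X\langle V\rangle\cap(X\setminus Z)_L$. Likewise, the value of the source is the
free abelian group on $X'\langle V\rangle\cap(X'\setminus Z')_L$.

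The map $\pi$ identifies $X'\setminus Z'$ with $X\setminus Z$. By the valuative
criterion of properness, a geometric point of this scheme extends to a
$\bar V$-point of $X'$ if and only if it extends to a $\bar V$-point of $X$. So
$\pi$ induces a bijection between the two bases, and Corollary \ref{criterion}
applies.
\end{proof}

The long exact sequence of Theorem \ref{C} is the Mayer--Vietoris sequence of this
isomorphism of relative homology groups.

\subsection{Comparison with higher Chow groups}

For cycles of positive dimension, flattening takes over the role that the
valuative criterion for symmetric powers played above.

\begin{theorem}\label{localization}
Let $Z$ be a closed subscheme of $X\in\Sch_k$ with complement $U$, and let
$r\ge0$. Restriction is a quasi-isomorphism
\[ z_{\equi}(X,r)(\Delta^\bullet)/z_{\equi}(Z,r)(\Delta^\bullet)
   \to z_{\equi}(U,r)(\Delta^\bullet). \]
\end{theorem}

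\begin{proof}
There is an exact sequence of presheaves with transfers
\[ 0\to z_{\equi}(Z,r)\to z_{\equi}(X,r)\to z_{\equi}(U,r)\to\mQ\to0, \]
which defines $\mQ$. By Theorem \ref{acyclic} it suffices to show that
$\mQ(V)=0$ for every perfect valuation ring $V\supset k$.

By Theorem \ref{temkin}, the group $\mQ(V)$ is generated by the classes of
integral cycles $W\in z_{\equi}(U,r)(S)$, where $S=\Spec A$ and $A\subset V$ is a
smooth subalgebra. Let $\overline W$ be the closure of $W$ in $S\times X$. By the
flattening theorem of Raynaud and Gruson \cite[Th\'eor\`eme 5.2.2]{RG}, there is a
birational blow-up $S'\to S$ such that the strict transform
$W'\subset S'\times X$ of $\overline W$ is flat over $S'$.

The map $\Spec V\to S$ is dominant, so it lifts to $S'$ by the valuative
criterion. By Theorem \ref{temkin} the lift factors through an $S$-morphism
$T\to S'$, where $T=\Spec A'$ for a smooth algebra $A\subset A'\subset V$. This
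morphism is dominant.

The closed subscheme $W'\times_{S'}T$ of $T\times X$ is flat over $T$, and its
generic fiber has pure dimension $r$. So each of its irreducible components
dominates $T$, and all its non-empty fibers have dimension $r$. Its cycle is
therefore an element of $z_{\equi}(X,r)(T)$. The restriction of this element to
$U$ has the same generic fiber as the pullback of $W$ to $T$. By Remark
\ref{generic} these two cycles agree. So the class of $W$ vanishes in $\mQ(T)$,
and hence in $\mQ(V)$.
\end{proof}

\begin{theorem}\label{chow}
For every $X\in\Sch_k$ and every $r\ge0$ the inclusion
\[ z_{\equi}(X,r)(\Delta^\bullet)\subset z_r(X,\bullet) \]
is a quasi-isomorphism.
\end{theorem}

\begin{proof}
Both complexes depend only on the reduced scheme of $X$, and both vanish for the
empty scheme. We argue by noetherian induction. Let $X$ be reduced and non-empty.
Choose a non-empty integral affine open $U\subset X$, with complement $Z$. The
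claim holds for $Z$ by induction and for $U$ by Theorem \ref{moving}. The
inclusion is a map between the localization sequences of Theorems
\ref{localization} and \ref{bloch}. So the claim holds for $X$ by the five lemma.
\end{proof}

For proper $X$ we have $\bZ_{\tr}(X)=z_{\equi}(X,0)$. Combining Theorems
\ref{doldthom} and \ref{chow} gives:

\begin{corollary}
Let $X$ be a projective scheme over a perfect field of characteristic $p$. For
every $n\ge0$ there are canonical isomorphisms
\[ \pi_n\big(\Hom(\Delta^\bullet,\Sym(X))^+\big)\cong H^S_n(X)\cong\CH_0(X,n). \]
\end{corollary}

\end{document}
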